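# Load Balancing for Weighted Jobs with Departures: The Power of Two Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs of different sizes arrive at and depart from $n$ servers. Each job is offered two random servers, must be assigned to one of them on arrival, and is never moved. Logarithmic guarantees are known when jobs never depart, and when all jobs have the same size. With both features present, we know of no guarantee of smaller order than that of random assignment, whose loss grows as the square root of the load. We give a policy that, for any fixed sequence of arrivals and departures with weights in $(0,1]$, keeps the maximum load within $O(\log n)$ of the highest average load seen so far. The guarantee holds at each time with high probability and does not depend on the number of jobs, the total weight, or the horizon. The policy tracks the conditional mean of an auxiliary loss system with two admission rates, whose distribution is insensitive to job sizes and departure times. We also bound the largest deviation from the current average load, and prove a matching lower bound for all policies. The results extend to the $(1+\beta)$-choice model and to allocation on graphs.

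**Keywords:** balanced allocation; weighted jobs; deletions; online algorithms; loss systems; insensitivity

## 1. Introduction

Large service systems often send each job to the less loaded of two randomly sampled servers. If jobs never leave, the busiest server then exceeds the average by an amount that does not grow with the number of jobs. This holds for identical jobs (Berenbrink et al. 2006) and for jobs with random sizes (Talwar and Wieder 2007, Peres et al. 2015). Virtual machines, stored objects and network flows, however, differ in size and also leave.

Departures change the problem. Bansal and Kuszmaul (2022) show that with at most $m$ identical jobs present, a fixed schedule of arrivals and departures can drive the greedy rule to an overload of $\Omega(\sqrt m)$ on four servers. They give another policy with overload $O(\log m)$, whose analysis matches jobs with interchangeable tokens and so needs identical jobs. Running that policy separately on each size class gives a bound in terms of the sum of the class peaks, which can be many times the peak of the total. This leads to our question:

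*Do two choices still give logarithmic overload when jobs have arbitrary sizes and depart at arbitrary times?*

We show that they do. Our starting point is an idea that Balseiro, Ma and Zhang (2023) use to price reusable resources. A loss system that switches between two admission rates at a threshold concentrates near that threshold, and its steady state is insensitive to the distribution of usage durations.

**Model.** A sequence of arrivals and departures, with job weights in $(0,1]$, is fixed in advance and revealed online. Each arriving job is offered a random set of servers. A parameter $\beta\in(0,1]$ measures how much choice the offers leave, and $\beta=1$ for two uniform choices.

**Performance Metric.** Let $W_t$ be the total weight present at time $t$ and $M_t$ its peak so far. The *overload* is the maximum load minus $M_t/n$. The *gap* is the largest distance between a server's load and $W_t/n$.

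**Overview of Analysis.** We attach to each server an auxiliary system, its *shadow*, which holds a Poisson number of identical units for each job. Poisson counts can be merged and split, so the shadow keeps a product-form distribution however the mix of job sizes changes. The real server cannot copy its shadow, because real jobs are indivisible. We instead steer it so that its imbalance equals a conditional expectation of the shadow's state. Jensen's inequality then transfers the shadow's exponential tails to the server.

**Results.** With probability $1-1/\mathrm{poly}(n)$ at any given time, our policy has overload $O(\beta^{-1}\log n)$ and gap
$$O\Big(\beta^{-1}\log n+\sqrt{(M_t-W_t)(\log n)/n}\Big).$$
Both terms of the gap are necessary. The overload bound is also tight in the $(1+\beta)$-choice model with $\beta\le 1/6$. For two uniform choices we do not determine the exact order of the overload, which lies between $\log\log n$ and $\log n$.

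**Organization of the Paper.** Section 2 reviews related work and Section 3 states the model. Section 4 defines shadows and reduces the real system to them. Section 5 proves the upper and lower bounds. Section 6 treats graphs and polynomial-time implementation, and Section 7 concludes.

## 2. Literature Review

**Balanced Allocation without Departures.** Azar et al. (1999) prove that two choices give maximum load $\log_2\ln n+O(1)$ for $n$ unit jobs, and that no online rule does better. Berenbrink et al. (2006) obtain the same overload for any number of jobs. For i.i.d. weights, Talwar and Wieder (2007) give bounds independent of the number of jobs. Peres et al. (2015) give logarithmic bounds that also cover the $(1+\beta)$-choice model and expanders. Bansal and Feldheim (2022) obtain polylogarithmic bounds on well-connected graphs by balancing a hierarchy of vertex sets, an idea we reuse in Section 6.1.

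**Balanced Allocation with Departures.** For at most $m$ unit jobs, Cole et al. (1998) and Vöcking (2003) bound the overload of greedy rules by $O(\log\log n+m/n)$. The closest work to ours is Bansal and Kuszmaul (2022). For unit jobs, with high probability in $m$, they obtain overload $O(\log m)$ with two choices, $O(\beta^{-1}\log m)$ in the $(1+\beta)$-choice model, and $\mathrm{polylog}(m)$ on well-connected graphs. They also allow $m$ to grow over time. We borrow their linear rule for choosing between two offered servers. Berenbrink et al. (2025) study random departures, and Bender et al. (2026) achieve constant overload when jobs may be moved. All of these results concern identical jobs.

**Insensitivity and Distribution-Preserving Algorithms.** Insensitivity of loss systems with state-dependent arrival rates is due to Brumelle (1978). Our shadow adapts the two-price policy that Balseiro et al. (2023) build on it. Aminian et al. (2026) maintain a Gibbs distribution over real and imaginary elements by resampling one element at a time, and Liu et al. (2022) preserve a Gaussian distribution in online discrepancy. Alweiss et al. (2021) bound an online process by showing that a Gaussian is a mean-preserving spread of it. We combine these two devices: a product form handles departures, and a mean-preserving coupling handles weights.

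## 3. Problem Formulation

### 3.1. Allocation Model

There are $n\ge2$ servers, initially empty. Operation $t=1,2,\dots$ is either the arrival of a new job $x$ with weight $w_x\in(0,1]$, or the departure of a job that is present. The sequence is arbitrary and may be infinite, but it does not depend on the offers or on the policy's random choices. The policy does not know future operations.

On arrival, job $x$ receives a nonempty offer $A_x\subseteq[n]$, drawn independently from a known distribution. The policy sees $w_x$ and $A_x$ and irrevocably chooses a *placement* $I_x\in A_x$.

**Assumption 1.** There is $\beta\in(0,1]$ such that for every $U\subseteq[n]$, with $u=|U|/n$,
$$\mathbb P(A_x\subseteq U)\le u-\beta u(1-u).$$

**Example 1.** Two independent uniform servers give $\mathbb P(A_x\subseteq U)=u^2$, so $\beta=1$. In the $(1+\beta)$-choice model, a job receives two such servers with probability $\beta$ and one otherwise. Assumption 1 then holds with equality.

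**Example 2.** Let $A_x$ be a uniform edge of a $\Delta$-regular graph. Then $\mathbb P(A_x\subseteq U)=u-e(U,U^c)/(\Delta n)$, where $e(U,U^c)$ counts the edges leaving $U$. Assumption 1 holds with $\beta$ equal to the conductance of the graph.

### 3.2. Performance Metrics

Let $\mathcal J_t$ be the set of jobs present after operation $t$, and let $L_{i,t}$ be their total weight on server $i$. Define
$$W_t=\sum_{x\in\mathcal J_t}w_x,\qquad M_t=\max_{s\le t}W_s,\qquad V_t=M_t-W_t .$$
We call $V_t$ the *vacancy*. These three quantities are deterministic. Our metrics are
$$\mathsf{Over}_t=\max_i L_{i,t}-\frac{M_t}{n},\qquad \mathsf{Gap}_t=\max_i\Big|L_{i,t}-\frac{W_t}{n}\Big|.$$
The benchmark $M_t/n$ is the capacity per server that would have been needed even if jobs could be split and moved.

### 3.3. Asymptotic Regime

All our bounds are non-asymptotic. They are of most interest under heavy load, where $M_t/n$ is arbitrarily large compared with $n$. If the largest weight is $w_{\max}$ instead of $1$, one rescales all weights by $w_{\max}$.

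## 4. Shadow-Guided Policies and Reduction to a Loss System

A shadow is specified by a set $U\subseteq[n]$ and parameters $q\in(0,1/2]$ and $b\in(0,1]$. Let $\gamma=1+b/8$, and let $\pi$ be the distribution on $\mathbb Z$ with $\pi(s)\propto\gamma^{-|s|}$. For $a\in(0,1/2]$ and $T\in\mathbb Z$, define the distribution
$$\nu_{a,T}(k)\ \propto\ \pi(T+k)\,\frac{a^k}{k!},\qquad k=0,1,2,\dots,$$
and let $m_a(T)$ be its mean. Equivalently,
$$(k+1)\,\nu_{a,T}(k+1)=a\,r(T+k)\,\nu_{a,T}(k),\qquad r(s)=\begin{cases}\gamma,& s<0,\\ 1/\gamma,& s\ge0.\end{cases}\tag{1}$$
These are the balance equations of a system that admits units at a high rate below a threshold and at a low rate above it.

**Lemma 1.** The distribution $\nu=\nu_{a,T}$ satisfies
$$\nu(0)\ge \tfrac14,\qquad \nu(1)\ge \tfrac a2,\qquad \tfrac a\gamma\le m_a(T)\le a\gamma,\qquad \sum_k k^2\nu(k)\le 2a.$$

The proof is in Appendix A.

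For a job $x$, write $a_x=qw_x$ and $B_x=\mathbf 1\{I_x\in U\}$. Let $p_x$ be the probability that $I_x\in U$ given the earlier placements. We require $p_x\le 2q$. Let $e_0$ and $e_1$ be the point masses at $0$ and $1$.

**Definition 1.** The *shadow* $(U,q,b)$ consists of a level $S\in\mathbb Z$, a count $N_x$ for each job present, and a pool count $Z$. Initially $S\sim\pi$ and $Z=0$. When job $x$ departs, $N_x$ is added to $Z$. When job $x$ arrives and the vacancy just before its arrival is $V$, three steps are taken.

1. An independent Poisson variable with mean $q(w_x-V)^+$ is added to $Z$.
2. Each unit of $Z$ is removed independently with probability $w_x/\max\{V,w_x\}$. Let $O_x$ be the number removed, and set $T_x=S-O_x$.
3. After the real placement $I_x$ is made, $N_x$ is drawn from
$$\nu_{a_x,T_x}+\frac{w_x}{4}(B_x-p_x)(e_1-e_0),\tag{2}$$
and $S$ is set to $T_x+N_x$.

Expression (2) is a probability distribution. If $B_x=1$, it moves mass at most $1/4$ from $0$ to $1$. If $B_x=0$, it moves mass $w_xp_x/4\le a_x/2$ from $1$ to $0$. Lemma 1 permits both.

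Let $\widehat{\mathbb E}$ denote expectation over the shadow's own randomness, with the real placements held fixed. The *steering term* of job $x$ is
$$y_x=4\Big(\frac{\widehat{\mathbb E}\,[m_{a_x}(T_x)]}{a_x}-1\Big).\tag{3}$$
It is a deterministic function of the operations so far and of the placements before $x$. In particular, it does not involve $p_x$. By Lemma 1, $|y_x|\le 4(\gamma-1)=b/2$.

**Definition 2.** A *shadow-guided policy* keeps a finite family of shadows. At each arrival it computes their steering terms, and draws $I_x$ from a distribution that is a function of these terms and satisfies $p_x\le2q$ for each shadow.

Such a policy uses only the expectations (3), and never a realization of a shadow. For the analysis, we first generate the placements and then generate the shadow given the placements. Thus $\widehat{\mathbb E}$ is conditional expectation given the placements.

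**Proposition 1 (Insensitivity).** Under a shadow-guided policy, for every sequence of operations and every $t$, the variables $S_t$, $Z_t$ and $(N_x)_{x\in\mathcal J_t}$ are independent, with
$$S_t\sim\pi,\qquad Z_t\sim\mathrm{Poisson}(qV_t),\qquad N_x\sim\mathrm{Poisson}(a_x).$$

*Proof.* The probability of a joint path is a product of placement probabilities and shadow transition probabilities, and no factor involves the future. We may therefore generate everything in chronological order. Given everything up to step 2 for job $x$, the variable $B_x$ has mean $p_x$. Averaging (2) over $B_x$ shows that $N_x$ has conditional distribution $\nu_{a_x,T_x}$. So the shadow on its own is a Markov chain that draws $N_x\sim\nu_{a_x,T_x}$ in step 3.

We show by induction that this chain preserves the stated distribution, which holds at time $0$. A departure merges two independent Poisson counts and raises the vacancy by $w_x$, as required.

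At an arrival, step 1 makes the pool Poisson with mean $q\max\{V,w_x\}$. Step 2 splits it into independent Poisson counts: $O_x$ with mean $a_x$, and a remainder with mean $q(V-w_x)^+$. The new vacancy is $(V-w_x)^+$, so the remainder has the required distribution.

The pair $(S,O_x)$ is now independent of all other counts, and
$$\mathbb P(T_x=T,\ O_x=k)=\pi(T+k)\,e^{-a_x}a_x^k/k!.$$
Hence $O_x$ has conditional distribution $\nu_{a_x,T_x}$ given $T_x$. Step 3 draws $N_x$ from this same conditional distribution. Therefore $(T_x+N_x,N_x)$ is distributed as $(S,O_x)$ and is independent of the other counts. ∎

The next proposition links the shadow to the real system. Define the *residual*
$$R_t=\sum_{x\in\mathcal J_t}w_x\,(B_x-p_x+q\,y_x).\tag{4}$$
This is the placement noise of the jobs present, plus their steering terms.

**Proposition 2 (Reduction).** Under a shadow-guided policy,
$$R_t=4\,\widehat{\mathbb E}\,[\,S_t-(Z_t-qV_t)\,].\tag{5}$$
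Consequently,
$$\mathbb E\,e^{sR_t}\le \tfrac43\exp(16s^2qV_t)\qquad\text{for }|s|\le b/72.\tag{6}$$

*Proof.* Consider
$$Q_t=S_t-(Z_t-qV_t)-\sum_{x\in\mathcal J_t}(N_x-a_x).\tag{7}$$
A departure moves $N_x-a_x$ from the sum to the pool term, so it leaves $Q$ unchanged. Steps 2 and 3 change $S$ by $N_x-O_x$. They change the subtracted terms by $(N_x-a_x)-(O_x-a_x)$, which is the same amount. So only step 1 changes $Q$, and $Q_t$ equals $S_0$ minus the sum of the centered Poisson variables added in step 1. These variables are independent of the placements and have mean zero. Hence $\widehat{\mathbb E}\,Q_t=0$.

By (2) and (3),
$$4\,\widehat{\mathbb E}\,[N_x-a_x]=4\big(\widehat{\mathbb E}\,[m_{a_x}(T_x)]-a_x\big)+w_x(B_x-p_x)=w_x(q\,y_x+B_x-p_x).$$
Summing over $\mathcal J_t$ and using $\widehat{\mathbb E}\,Q_t=0$ gives (5).

For (6), put $\rho=1/\gamma$. For $|\lambda|<\ln\gamma$,
$$\mathbb E\,e^{\lambda S_t}=\frac{(1-\rho)^2}{(1-\rho e^{\lambda})(1-\rho e^{-\lambda})}.$$
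This function is even and convex. At $\lambda=\frac12\ln\gamma$ it equals $(1+\sqrt\rho)^2/(1+\sqrt\rho+\rho)\le 4/3$. Since $\ln\gamma\ge b/9$, it is at most $4/3$ for all $|\lambda|\le b/18$. For the same $\lambda$,
$$\mathbb E\,e^{-\lambda(Z_t-qV_t)}=\exp\big(qV_t(e^{-\lambda}-1+\lambda)\big)\le\exp(\lambda^2qV_t).$$
Apply Jensen's inequality to (5), use the independence in Proposition 1, and take $\lambda=4s$. ∎

## 5. Main Results

### 5.1. Performance of Existing Policies

If each job is placed uniformly at random, Bernstein's inequality gives overload $O(\sqrt{M_t(\log n)/n}+\log n)$. The square-root term is attained by unit jobs under heavy load. Table 1 compares this baseline with earlier results and with ours.

| Weights | Departures | Source | Overload |
|---|---|---|---|
| arbitrary in $(0,1]$ | yes | random assignment | $O(\sqrt{M_t(\log n)/n}+\log n)$ |
| i.i.d., light-tailed | no | Peres et al. (2015) | $O(\log n)$ |
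| unit, at most $m$ jobs | yes | Bansal and Kuszmaul (2022) | $O(\log m)$ |
| arbitrary in $(0,1]$ | yes | Theorem 1 | $O(\log n)$ |

*Table 1. Overload with two choices at a given time. The third row holds with high probability in $m$, and the others with high probability in $n$.*

### 5.2. Upper Bound for the Two-Rate Policy

**Definition 3.** The *two-rate policy* keeps one shadow $(\{i\},1/n,\beta)$ for each server $i$. Let $y_{x,i}$ be their steering terms for job $x$, and let $\bar y_x$ be the average of these terms. The policy places $x$ on server $i$ with probability
$$p_{x,i}=\frac{1+y_{x,i}-\bar y_x}{n}.\tag{8}$$

**Theorem 1.** Under Assumption 1, the two-rate policy can be implemented with the offers. For every sequence of operations, every $t$ and every $\delta\in(0,1)$, let $\ell=\ln(3n/\delta)$. Each of the following holds with probability at least $1-\delta$:
$$\mathsf{Over}_t\le\frac{144\,\ell}{\beta},\qquad\qquad \mathsf{Gap}_t\le\frac{288\,\ell}{\beta}+16\sqrt{\frac{V_t\,\ell}{n}}.$$

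**Implications of Theorem 1.**

1. With two choices, the overload is $O(\log n)$ for any mix of sizes. The policy needs no bound on the peak and no lower bound on the weights.
2. Whenever the system is at its peak, every server is within $O(\beta^{-1}\log n)$ of the average, from above and from below.
3. By Example 2, the overload is $O(\log n)$ on every regular expander.

### 5.3. Proof of Theorem 1

We first show that (8) can be realized. We then express the loads through the residuals, and finally bound the tails.

**Step 1. Implementation.** We use the following standard fact, proved in Appendix B.

**Lemma 2.** Let $p$ be a probability vector with $p(U)\ge\mathbb P(A_x\subseteq U)$ for all $U\subseteq[n]$. Then some randomized rule selects a server from $A_x$ whose distribution is $p$.

The steering terms lie in $[-\beta/2,\beta/2]$. So (8) is a probability vector with entries at most $2/n$, as Definition 2 requires. For a nonempty proper subset $U$, let $\bar y_U$ and $\bar y_{U^c}$ be the average steering terms on $U$ and on its complement. Then
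$$\sum_{i\in U}p_{x,i}=u+u(1-u)(\bar y_U-\bar y_{U^c})\ \ge\ u-\beta u(1-u).$$
Assumption 1 and Lemma 2 now give the rule. In Example 1 it is explicit: when offered $i$ and $j$, choose $i$ with probability $\frac12+\frac{y_{x,i}-y_{x,j}}{2\beta}$.

**Step 2. Loads in terms of residuals.** Let $R_{i,t}$ be the residual of server $i$'s shadow, and let $\bar R_t$ be the average residual. Substituting (8) into (4) gives
$$R_{i,t}=L_{i,t}-\frac1n\sum_{x\in\mathcal J_t}w_x(1-\bar y_x).$$
The subtracted term does not depend on $i$. Therefore
$$L_{i,t}-W_t/n=R_{i,t}-\bar R_t.\tag{9}$$

**Step 3. Exponential moments.** Put $v=V_t/n$. By convexity of the exponential and (6), for $|s|\le\beta/144$,
$$\mathbb E\,e^{s(L_{i,t}-W_t/n)}\le\frac12\,\mathbb E\,e^{2sR_{i,t}}+\frac1{2n}\sum_{j=1}^n\mathbb E\,e^{-2sR_{j,t}}\le\frac43\,e^{64s^2v}.\tag{10}$$

**Step 4. Tail bounds.** Take $s=\beta/144$, so that $64s\le1$. Since $M_t/n=W_t/n+v$, Markov's inequality gives
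$$\mathbb P(L_{i,t}>M_t/n+\ell/s)\le\tfrac43\,e^{64s^2v-sv-\ell}\le\tfrac43\,e^{-\ell}.$$
A union bound over the servers proves the bound on the overload.

For the gap, suppose that a random variable $X$ satisfies $\mathbb E\,e^{sX}\le\frac43e^{\sigma^2s^2}$ for $|s|\le s_0$. Markov's inequality at $s=\pm\min\{s_0,\sqrt\ell/\sigma\}$ gives
$$\mathbb P\big(|X|>2\ell/s_0+2\sigma\sqrt\ell\,\big)\le\tfrac83\,e^{-\ell}.\tag{11}$$
Apply this to (10) with $s_0=\beta/144$ and $\sigma^2=64v$. The union bound over the servers is $\frac83ne^{-\ell}<\delta$. ∎

### 5.4. Lower Bound for General Policies

Simple sequences of unit jobs already force both terms of Theorem 1. The constructions are standard. Part (a) follows the lower bound of Peres et al. (2015), and part (b) quantifies a folklore example recorded by Bansal and Kuszmaul (2022).

**Theorem 2.** Consider the $(1+\beta)$-choice model with $\beta\in(0,1]$ and $n\ge4$. Let $\ell\ge100$ and fix any policy.

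(a) There is a sequence of unit arrivals after which $\mathsf{Gap}\ge\ell/(100\beta)$ with probability at least $e^{-\ell}$. If $\beta\le1/6$, the same holds for $\mathsf{Over}$.

(b) For every integer $m\ge n\ell$, there is a sequence of $m$ unit arrivals followed by departures after which $\mathsf{Gap}\ge\frac16\sqrt{m\ell/n}$ with probability at least $e^{-\ell}$. Here the vacancy is at most $m$.

**Implications of Theorem 2.** For failure probabilities $\delta\le1/n$, we have $\ln(3n/\delta)=\Theta(\ln(1/\delta))$. In this range, neither term in the gap bound of Theorem 1 can be improved by more than a constant factor.

### 5.5. Proof of Theorem 2

We use the reverse Chernoff bound of Klein and Young (2015). If $X\sim\mathrm{Binomial}(k,r)$ with $r\le1/2$, and $\varepsilon\in(0,1/2]$ satisfies $\varepsilon^2rk\ge3$, then
$$\mathbb P\big(X\ge(1+\varepsilon)rk\big)\ge e^{-9\varepsilon^2rk}.\tag{12}$$

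**Part (a), $\beta\le1/6$.** Insert $k=\lfloor n\ell/(81\beta^2)\rfloor$ jobs and put $\mu=k/n$. Then $0.99\,\ell\le81\beta^2\mu\le\ell$. Each job is offered only server 1 with probability at least $r=(1-\beta)/n$. Take $\varepsilon=3\beta$, for which $3\le\varepsilon^2rk\le\ell/9$. By (12), with probability at least $e^{-\ell}$, server 1 has load at least
$$(1+3\beta)(1-\beta)\mu\ge(1+\beta)\mu.$$
The overload and the gap are then at least $\beta\mu\ge\ell/(100\beta)$.

**Part (a), $\beta>1/6$.** Insert $k=\lfloor n\ell/4\rfloor$ jobs. Server 1 is never offered with probability at least $(1-2/n)^k\ge e^{-4k/n}\ge e^{-\ell}$. The gap is then at least $k/n\ge\ell/5\ge\ell/(100\beta)$.

**Part (b).** Insert $m$ jobs, and then delete each independently with probability $1/2$. Condition on the placements. Let the two most loaded servers hold $k_1\ge k_2$ jobs, so that $k=k_1+k_2\ge2m/n$.

Let $X$ count the survivors on the first server plus the deleted jobs on the second. Then $X\sim\mathrm{Binomial}(k,1/2)$, and the final difference between the two loads is $X-k_2\ge X-k/2$. Apply (12) with $\varepsilon=\sqrt{2\ell/(9k)}\le1/3$. With probability at least $e^{-\ell}$, the difference is at least $\sqrt{k\ell/18}\ge\frac13\sqrt{m\ell/n}$. The gap is at least half of this difference. By averaging, some fixed set of departures achieves the same probability. ∎

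### 5.6. On the Power of Two Rates

**Intuition on departures.** A balancing policy gives its jobs a bias toward servers that are currently light. Bansal and Kuszmaul (2022) defeat the greedy rule by collecting jobs with similar biases and removing them together. Proposition 1 rules this out for the shadow. Its counts are independent, so no prespecified group of jobs has more than Poisson fluctuations. Two rates are enough to hold the level near zero at the same time.

**Intuition on weights.** A job of weight $w$ adds variance of about $w^2/n$ to a server. This is not additive in $w$: replacing one large job with many small ones preserves the total weight but changes the noise. The shadow gives each job variance $w/n$, which is additive and is at least as large. The surplus noise is harmless, because the conditional expectation in (5) removes it.

## 6. Extensions

### 6.1. Extension to Arbitrary Regular Graphs

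On a graph with poor expansion, such as a cycle, Theorem 1 is weak. Attaching shadows to sets of servers gives a polylogarithmic bound on every connected graph of bounded regular degree.

**Proposition 3.** Let the offer be a uniform edge of a connected $\Delta$-regular graph. Put $h=\lceil\log_2n\rceil$ and $\ell=\ln(6n/\delta)$. There is a policy such that, for every sequence of operations and every $t$, with probability at least $1-\delta$,
$$\mathsf{Gap}_t\le288\,\Delta h^2\ell+112\sqrt{V_t\ell/n}.$$
On this event $\mathsf{Over}_t=O(\Delta h^2\ell)$.

*Proof.* Number the vertices in depth-first order of a rooted spanning tree, so that every subtree is an interval. Halve $[n]$ recursively into intervals whose sizes differ by at most one. This takes $h$ levels. For an interval $U$ with halves $U_1,U_2$, define a vector $\phi_U$ and a linear functional $c_U$ by
$$\phi_U=\frac{\mathbf 1_{U_1}}{|U_1|}-\frac{\mathbf 1_{U_2}}{|U_2|},\qquad c_U(f)=\frac{|U_2|f(U_1)-|U_1|f(U_2)}{|U|},$$
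where $f(U_j)=\sum_{i\in U_j}f_i$. The vectors $\phi_U$ and the all-ones vector form an orthogonal basis, and $c_U(f)$ is the coefficient of $\phi_U$ in $f$.

*The policy.* Give each half $H$ a shadow with
$$q_H=\min\{|H|/n,\,1/2\},\qquad b_H=\frac1{h\Delta nq_H}\le1.$$
Each vertex is offered with probability $2/n$, so the requirement $p_x\le2q_H$ holds automatically. The steering terms satisfy $|q_Hy_H|\le1/(2h\Delta n)$. For the current job, set
$$z_U=\frac{|U_2|\,q_{U_1}y_{U_1}-|U_1|\,q_{U_2}y_{U_2}}{|U|},\qquad z=\sum_Uz_U\phi_U,$$
and use the placement distribution $p_i=1/n+z_i$. Note that $|z_U|\le1/(2h\Delta n)$.

To realize $p$, let $\Gamma$ be the subtree below a tree edge. We have $\phi_U(\Gamma)=0$ unless $U$ meets both $\Gamma$ and its complement, which happens for at most two intervals per level. Also $|\phi_U(\Gamma)|\le1$. Hence $|z(\Gamma)|\le1/(\Delta n)$.

When that tree edge is offered, choose its lower endpoint with probability $(1+\Delta n\,z(\Gamma))/2$. On all other edges use a fair coin. Each edge is offered with probability $2/(\Delta n)$, so the bias moves probability $z(\Gamma)$ into $\Gamma$. The resulting distribution is $p$.

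*The bound.* Let $R_H$ be the residual of the shadow of $H$ at time $t$. Since $c_U(p)=z_U$ for every job, (4) gives
$$c_U(L_{\cdot,t})=\frac{|U_2|R_{U_1}-|U_1|R_{U_2}}{|U|}.$$
Expanding the load vector in the basis,
$$|L_{i,t}-W_t/n|\le\sum_{U\ni i}\Big(\frac{|R_{U_1}|}{|U_1|}+\frac{|R_{U_2}|}{|U_2|}\Big).$$
There are fewer than $2n$ shadows. By (6) and (11), with probability at least $1-\delta$ all of them satisfy
$$\frac{|R_H|}{|H|}\le144\,h\Delta\ell+8\sqrt{\frac{V_t\ell}{n|H|}}.$$
At most $h$ intervals $U$ appear in the sum. Their sizes are at least $2$ and grow by a factor of at least $3/2$, and each half has size at least $|U|/3$. So the terms $|H|^{-1/2}$ sum to at most $\sqrt6/(1-\sqrt{2/3})<14$. This proves the bound on the gap.

Finally, $\mathsf{Over}_t\le\mathsf{Gap}_t-V_t/n$ and $112\sqrt{V_t\ell/n}\le V_t/n+56^2\ell$. ∎

### 6.2. Extension to Polynomial-Time Implementation

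The expectation in (3) need not be computed exactly. Keep $K$ simulated copies of each shadow, using independent randomness, and replace $\widehat{\mathbb E}$ in (3) by the average over the copies. In the $(1+\beta)$-choice model, including $\beta=1$, each operation then needs $O(nK)$ one-dimensional draws and evaluations of $m_a(T)$. We count these as unit-cost operations.

**Proposition 4.** Suppose that $M_t\le\bar M$ for a known $\bar M$, and let $K\ge32(144n/\beta^2+3\bar M)/\delta$. Then Theorem 1 holds for the simulated policy, with both bounds increased by $2$ and with failure probability $2\delta$.

The number $\bar M$ affects only the running time. The guarantee still refers to the actual peak $M_t$.

*Proof.* The averaged steering terms still lie in $[-\beta/2,\beta/2]$, so Step 1 applies. Let $p_x$ now denote the placement probability given the whole past, including all copies. Given this past, averaging (2) over $B_x$ again yields $\nu_{a_x,T_x}$. So each copy satisfies Proposition 1.

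Fix a server. For copy $k$, let
$$\eta_x^k=N_x^k-m_{a_x}(T_x^k)-\frac{w_x}4(B_x-p_x).$$
Given the past and $I_x$, these variables have mean zero and are independent across $k$. They are therefore orthogonal across all pairs $(x,k)$. Lemma 1 gives $\mathbb E(\eta_x^k)^2\le2a_x$.

By (4) and (7), $R_t=R_t'-\xi_t$, where
$$R_t'=\frac4K\sum_k\big(S_t^k-Z_t^k+qV_t\big),\qquad \xi_t=\frac4K\sum_k\Big(Q_t^k+\sum_{x\in\mathcal J_t}\eta_x^k\Big).$$
By Jensen's inequality over the copies, $R_t'$ satisfies (6).

The variables $Q_t^k$ are independent across $k$ and have mean zero. The distribution $\pi$ has variance $2\gamma/(\gamma-1)^2\le144/\beta^2$, and the Poisson variables added in step 1 have total mean $M_t/n$. Hence
$$\mathbb E\,\xi_t^2\le\frac{32}{K}\Big(\frac{144}{\beta^2}+\frac{3M_t}{n}\Big)\le\frac\delta n.$$
By Chebyshev's inequality, $|\xi_t|\le1$ for all servers with probability at least $1-\delta$. On this event, replacing $R$ by $R'$ changes (9) by at most $2$. Steps 3 and 4, applied to $R'$, complete the proof. ∎

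## 7. Conclusion

Two random choices keep the overload logarithmic in the number of servers, even when jobs have arbitrary bounded sizes and depart according to an arbitrary fixed schedule. The proof represents the real imbalance as the conditional mean of an insensitive two-rate system.

Two questions remain. First, for two uniform choices our bound is tight for the gap, but the lower bound on the one-sided overload is only the $\Omega(\log\log n)$ of Azar et al. (1999). We do not know which order is correct for general weights. Second, we assume that each arrival receives a fresh offer. If a departed job can return with its old offer, the placement noise is no longer a martingale difference, and Proposition 1 does not apply. Bansal and Kuszmaul (2022) prove a polynomial lower bound in that model for policies that ignore job identities.

## Appendix A. Proof of Lemma 1

We have $\gamma\le9/8$ and $a\gamma\le9/16$. By (1), $\nu(k)\le\nu(0)(a\gamma)^k/k!$. Summing over $k$ gives
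$$\nu(0)\ge e^{-a\gamma}\ge e^{-9/16}>9/16.$$
Again by (1), $\nu(1)\ge a\,\nu(0)/\gamma\ge a/2$.

Summing (1) over $k$ gives $m_a(T)=a\sum_kr(T+k)\nu(k)$, which lies in $[a/\gamma,a\gamma]$. Multiplying (1) by $k$ and summing gives $\sum_kk(k-1)\nu(k)\le a\gamma\,m_a(T)\le(a\gamma)^2$. Hence
$$\sum_kk^2\nu(k)\le a\gamma(1+a\gamma)\le\tfrac98\cdot\tfrac{25}{16}\,a<2a.\qquad∎$$

## Appendix B. Proof of Lemma 2

Build a network with three kinds of arcs:

- an arc of capacity $\mathbb P(A_x=A)$ from a source to each possible offer $A$;
- an arc of infinite capacity from $A$ to each server in $A$;
- an arc of capacity $p_i$ from server $i$ to a sink.

Consider a finite cut, and let $U$ be the set of servers on its source side. Every offer not contained in $U$ lies on the sink side. So the cut has capacity at least $1-\mathbb P(A_x\subseteq U)+p(U)\ge1$. By the max-flow min-cut theorem there is a flow of value $1$, and it saturates all source and sink arcs. Given the offer $A$, select server $i$ with probability proportional to the flow from $A$ to $i$. ∎
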